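# A categorical $p$-adic local Langlands correspondence on the Emerton–Gee stack for $\mathrm{GL}_2(\mathbb Q_p)$ and every prime $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$, we embed the bounded derived category of finitely generated smooth $p$-power torsion representations of $\mathrm{GL}_2(\mathbb Q_p)$ fully faithfully into that of coherent sheaves on the rank two Emerton–Gee stack. The representations need not be admissible or have a central character. This is the embedding conjectured by Emerton–Gee–Hellmann. The proof also applies with a fixed central character, where it extends the theorem of Dotto–Emerton–Gee to $p=2$ and $p=3$.

## 1. Introduction

### 1.1. Context

Let $G=\mathrm{GL}_2(\mathbb Q_p)$, and let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_p$. Let $\mathcal A$ be the category of smooth representations of $G$ on torsion $\mathcal O$-modules, and $\mathcal A^{\rm fg}$ the subcategory of finitely generated ones. Let $\mathcal X$ be the stack of rank two étale $(\varphi,\Gamma)$-modules [EG]. Emerton, Gee and Hellmann conjecture that there is a fully faithful functor from $D^b(\mathcal A^{\rm fg})$ to $D^b(\operatorname{Coh}\mathcal X)$ [EGH, §6.1].

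The known results fix a central character $\zeta$. Johansson, Newton and Wang-Erickson [JNW] treat locally finite representations for $p\ge5$, with a stack of Galois representations as target. Dowd [Do] extends this to $p=3$. Locally finite representations do not include compact inductions, which are the representations attached to weights and types. These are covered by the following result, in which a subscript $\zeta$ fixes the central character or the determinant.

**Theorem 1.1.1** ([DEG, Theorem 1.1.1]). *For $p\ge5$ there is a fully faithful functor $D^b(\mathcal A^{\rm fg}_\zeta)\to D^b(\operatorname{Coh}\mathcal X_\zeta)$.*

Extending this theorem to $p=3$ is the problem raised in [Do, §1.3]. There are three obstacles to a statement for all $p$ without a central character.

- The proof in [DEG] glues along an explicitly described open substack of $\mathcal X_\zeta$, and the geometry changes for small $p$.
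- For $p\le3$ the Steinberg block has infinite global dimension. A kernel with the correct endomorphism algebra then need not give a functor between bounded categories. Boundedness is left open in [Do, §5.5].
- For $p=2$ the Steinberg block is residually scalar, and the central character cannot be removed by extracting a square root.

### 1.2. Main results

**Theorem 1.2.1.** *For every prime $p$ there is an exact $\mathcal O$-linear fully faithful functor*
$$F:D^b(\mathcal A^{\rm fg})\longrightarrow D^b(\operatorname{Coh}\mathcal X).$$
*For $\pi\in\mathcal A^{\rm fg}$ it has the following properties.*

(a) *$F(\pi)$ lies in degrees $-1$ and $0$. It lies in degree $0$ if $\pi$ embeds in the compact induction of a finite representation of $\mathrm{GL}_2(\mathbb Z_p)$.*

(b) *On a smooth chart of a sufficiently thick algebraic substack of $\mathcal X$, with universal module $D$, the sheaf $H^0F(\pi)$ is $(L(D)\otimes_{\mathcal O}\pi)_G$. Here $L(D)$ is the smallest $G$-stable open submodule of Colmez's $D\boxtimes\mathbb P^1$.*

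(c) *Along the locus with residual semisimplification $\theta$, the completion of $F(\pi)$ is that of $M(\pi)\otimes^L_H\mathfrak W$. Here $H$ is the endomorphism algebra of the block, $M(\pi)$ is the $H$-module attached to $\pi$, and $\mathfrak W$ is the sheaf of §4.1.*

**Theorem 1.2.2.** *For every prime $p$ and every continuous $\zeta:\mathbb Q_p^\times\to\mathcal O^\times$, the same construction gives a fully faithful functor $D^b(\mathcal A_\zeta^{\rm fg})\to D^b(\operatorname{Coh}\mathcal X_\zeta)$.*

*Proof of both theorems.* The functors are constructed in §§5.3 and 6.1. Full faithfulness is Theorem 6.3.1. ∎

Passing to ind-completions gives embeddings into ind-coherent sheaves. For $p=3$, the restriction of $\mathfrak W$ to the fixed determinant locus is Dowd's kernel. So (a) and (c) also answer the question in [Do, §5.5]. The functor is not $t$-exact, because $H^0F$ kills characters.

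**Remark 1.2.3.** The conjecture of [EGH] also predicts compatibility with duality and with potentially crystalline substacks. We do not prove these properties. Nor do we compare $F$ with the functor of [DEG] when $p\ge5$.

### 1.3. Relation to the work of Dotto–Emerton–Gee and others

The idea of using $D\boxtimes\mathbb P^1$ in families as a kernel, and of comparing it with [JNW] after completion, is due to [DEG]. Versions of Lemma 3.1.1 and Proposition 2.4.2 appear in [DEG22] and [DEG]. We do not use results from these two papers, or from [JNW] or [Do].

Our route differs in three ways.

- We define the kernel as a minimal lattice, which avoids developing $D^\natural$ in families.
- We treat all reducible blocks with one Koszul complex. Its form is borrowed from the window constructions of [HL] and [ŠV].
- We replace localization and gluing by Nakayama's lemma over the spherical Hecke algebra.

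The use of good filtrations follows [JNW]. The resolution in §3.4 is modelled on [Pa13, §10] and [Do, §3.2]. The main external inputs are the theorems of Colmez [Co], Paškūnas–Tung [PT] and Böckle–Iyengar–Paškūnas [BIP].

### 1.4. Outline

Sections 2 and 3 prepare the Galois and representation-theoretic sides. Section 4 constructs the kernel on a block and bounds its flat dimension. Section 5 constructs coherent sheaves on $\mathcal X$, and §6 proves full faithfulness.

### 1.5. Notation and conventions

Let $\varpi$ be a uniformizer of $\mathcal O$ and $k$ its residue field. Put $K=\mathrm{GL}_2(\mathbb Z_p)$. The centre, upper triangular subgroup and diagonal torus are $Z$, $B$ and $T$. Let $\mathcal G=\operatorname{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$, with cyclotomic character $\varepsilon$ reducing to $\omega$. Uniformizers correspond to geometric Frobenius elements. We write $\vee$ for Pontryagin duals and $*$ for linear duals.

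A *finite ring* is an $\mathcal O$-algebra of finite cardinality. A *coefficient ring* is a finite type $\mathcal O/\varpi^a$-algebra for some $a$. Our constructions commute with finite extension of $\mathcal O$, and our assertions can be checked after such an extension. We therefore enlarge $\mathcal O$ whenever a given point or representation needs to be rational over $k$. Points of $\mathcal X$ are finite type points.

We use the following facts from [EG].

1. $\mathcal X$ is a noetherian formal algebraic stack with affine diagonal. If $\mathcal I$ is the ideal of $\mathcal X_{\rm red}$, then $\mathcal X$ is the union of the finite type algebraic stacks $\mathcal X_n$ cut out by $\mathcal I^n$.
2. Over finite rings, $\mathcal X$ classifies representations of $\mathcal G$. The framed deformation ring $R_x$ is versal at a point $x$.
3. Over coefficient rings, the Herr complex is perfect in degrees $[0,2]$, commutes with base change, and classifies extensions. Over finite rings it computes Galois cohomology. Rank one modules are characters of $\mathbb Q_p^\times$ tensored with line bundles.
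4. Crystalline representations with fixed Hodge–Tate weights define a closed $p$-adic formal substack. Its special fibre is algebraic of finite type.

We put $\operatorname{Coh}\mathcal X=\bigcup_n\operatorname{Coh}\mathcal X_n$. Define $\delta_D$ by requiring that $\det D$ have character $\delta_D\varepsilon$. Then $\mathcal X_\zeta$ is the closed substack where $\delta_D=\zeta^{-1}$. Dualizing $D$ gives the normalization of [DEG]. Scalar automorphisms act on our sheaves with weight one, so rigidifying the determinant does not change their Ext groups.

A Serre subcategory $\mathcal S$ of a noetherian abelian category $\mathcal C$ has the *Artin–Rees property* if every subobject from $\mathcal S$ of an object of $\mathcal C$ injects into some quotient lying in $\mathcal S$. Injectives of $\operatorname{Ind}\mathcal S$ then remain injective in $\operatorname{Ind}\mathcal C$.

## 2. Galois deformation theory

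### 2.1. Moduli problems

Fix a semisimple $\theta:\mathcal G\to\mathrm{GL}_2(k)$, either absolutely irreducible or a sum of two characters. Let $(R,\mathfrak m)$ be its pseudodeformation ring, with no determinant condition. It is topologically generated by traces and determinants. Its universal Cayley–Hamilton algebra $E^{\rm CH}$ is finite over $R$ [Ch, WE].

Let $A$ be the finite type $R$-algebra representing compatible homomorphisms $E^{\rm CH}\to M_2$. Put $\mathfrak X=[\operatorname{Spec}A/\mathrm{GL}_2]$, with universal bundle $V$. Let $\Lambda_Z$ be the deformation ring of the character $\omega^{-1}\det\theta$ of $Z$. The character $\varepsilon^{-1}\det V$ makes $A$ a $\Lambda_Z$-algebra.

Every nonempty closed substack of $\mathfrak X$ meets the fibre over $\mathfrak m$ [WE, Theorem 2.20]. The completions of $A$ at closed points of this fibre are the rings $R_x$.

By [BIP, §1], $A$ is therefore reduced, flat over $\mathcal O$ and $\Lambda_Z$, and a local complete intersection of pure dimension $9$. Its absolutely irreducible locus is dense. The same reference shows that framed deformation rings with fixed determinant are $\mathcal O$-flat domains.

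### 2.2. Endomorphisms of the universal bundle

Put $E=\operatorname{End}_{\mathfrak X}(V)$.

**Proposition 2.2.1.** *We have $\operatorname{Ext}^i_{\mathfrak X}(V,V)=0$ for $i>0$. The map $\Lambda_Z[[\mathcal G]]\to E$ is surjective, and its kernel is the intersection of the kernels of all $\overline{\mathbb Q}_p$-representations with reduction $\theta$. If $\theta$ is reducible, $E$ is generated as an $R$-algebra by three elements.*

*Proof.* The description of the kernel holds because $A$ is reduced and $\mathcal O$-flat. Since $\operatorname{tr}g=g+\det(g)g^{-1}$, the rings $\Lambda_Z[[\mathcal G]]$ and $E^{\rm CH}$ have the same image in $E$.

If $\theta$ is irreducible, then $E^{\rm CH}=M_2(R)$ and $\mathfrak X=\operatorname{Spec}R\times B\mathbb G_m$. The assertions follow.

Suppose that $\theta$ is a sum of distinct characters. Then $E^{\rm CH}$ is a generalized matrix algebra, and $\mathfrak X=[\operatorname{Spec}S/T]$. The $R$-algebra $S$ is generated by the two off-diagonal corners, which have opposite weights [BC, §1.3], [WE, §2]. This gives vanishing and surjectivity. Each corner needs at most two generators, because the relevant $H^1$ has dimension at most two. An idempotent and two antidiagonal elements therefore generate $E$.

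In the remaining case, twist so that $\theta=1\oplus1$. The group $\mathcal G$ acts through its maximal pro-$p$ quotient. This has a presentation $\langle g_1,g_2,g_3\mid r\rangle$, where $r=g_3$ for odd $p$ [NSW, Chapter VII].

Let $A^0=\mathcal O[M_2^3]$, with generic matrices $g_i-1$. By [Don], its invariant ring $R^0$ is generated by traces and determinants of words. Applying the same theorem to four matrices shows that $E^0=(A^0\otimes M_2)^{\mathrm{GL}_2}$ is spanned over $R^0$ by words.

Complete $R^0$ at the origin of its special fibre, and let $A^1,E^1$ be the resulting base changes. Then $E^1$ is a profinite local ring, so $r$ defines an element of it. We have
$$A=A^1/(\text{entries of }r-1).$$
Indeed, the right side carries a representation with continuous pseudorepresentation lifting $\theta$, and this gives an inverse to the evident map to $A$.

The dimensions of $A^1$ and $A$ along the closed fibre are $13$ and $9$. So the Koszul complex with terms $A^1\otimes\bigwedge^j\mathrm{ad}$ resolves $A$ along that fibre, and hence everywhere by equivariance.

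The reduction of $V\otimes\bigwedge^j\mathrm{ad}$ has a good filtration. For odd $p$, the module $\bigwedge^j\mathrm{ad}$ is a sum of trivial modules and copies of $\operatorname{Sym}^2V\otimes\det^{-1}$. For $p=2$, its composition factors are $k$ and $V^{(1)}\otimes\det^{-1}$, and $V\otimes V^{(1)}=\operatorname{Sym}^3V$.

Good filtrations are preserved by tensor products, and $k[M_2]$ has one [Ja, II.4]. Hence the Koszul complex tensored with $V\otimes V^*$ has terms with no higher cohomology. This proves the vanishing and shows that $E^1\to E$ is onto. ∎

### 2.3. The reducible locus

Assume that $\theta$ is reducible. Let $\Lambda$ be the product, over the one or two ordered pairs of characters with sum $\theta$, of the deformation rings of these pairs. It is a reduced complete intersection of dimension $5$, with universal characters $\chi_1,\chi_2$.

Both maps $\chi_i:E\to\Lambda$ are surjective. They have the same kernel $J$, since an involution of $\Lambda$ exchanges them.

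Let $q:Y=[\operatorname{Spec}A/B]\to\mathfrak X$ be the bundle of lines in $V$, with tautological sequence
$$0\to\mathcal L_1\to V\to\mathcal L_2\to0.$$
Put $\mathcal N=\mathcal L_1\mathcal L_2^{-1}=\omega_{Y/\mathfrak X}$. We say that the character of $T$ defining $\mathcal N^m$ has *weight* $m$.

Choose three generators of $E$, with upper right entries $u_i$ and lower left entries $c_i$. These elements of $A$ have weights $-1$ and $1$. Put
$$A_B=A/(c_1,c_2,c_3),\qquad A_{\bar B}=A/(u_1,u_2,u_3).$$
Then $\mathfrak X_B=[\operatorname{Spec}A_B/B]\subset Y$ classifies stable lines. Write $\mathcal O_B$ for its structure sheaf and $\nu:\mathfrak X_B\to\mathfrak X$ for the projection.

**Lemma 2.3.1.** (a) *We have $A_B=\Lambda[u_1,u_2,u_3]/(\ell)$, where $\ell=\sum\lambda_iu_i$. The common zero set of the $\lambda_i\in\Lambda$ is the locus $\chi_1=\chi_2\varepsilon$.*

(b) *If an equivariant $A_B$-module $N$ has weights $\le0$, then $R\Gamma(\mathfrak X_B,N)$ is its weight zero part.*

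*Proof.* (a) A triangular representation consists of two characters and a cocycle. Thus $A_B$ is the symmetric algebra of the $\Lambda$-module corepresenting $Z^1(\mathcal G,\chi_1\chi_2^{-1}\otimes-)$.

The group $\mathcal G$ has cohomological dimension two. With the Euler characteristic formula, this shows that $Z^1$ and $H^2$ are universally the kernel and cokernel of a map of free modules whose ranks differ by two. The support of $H^2$ is the stated locus, which has codimension two.

The corepresenting module therefore has rank two and projective dimension at most one. The relations among its three generators $u_i$ form a free module of rank one.

(b) The coordinate on the unipotent radical of $B$ has weight $-1$. So the normalized cochain complex of the radical has negative weights in positive degrees. Now take $T$-invariants. ∎

Let $\mathrm{Kos}$ be the Koszul complex on $Y$ of $(c_i):\mathcal N^{\oplus3}\to\mathcal O_Y$.

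**Lemma 2.3.2.** *The only nonzero homology sheaves of $\mathrm{Kos}$ are $H_0=\mathcal O_B$ and $H_1\simeq\mathcal O_B\otimes\mathcal N$. The complex $\mathrm{Kos}\otimes_AA_{\bar B}$ has homology $\Lambda$ in degrees $0$ and $1$, of weights $0$ and $1$ respectively, and no other homology. A generator of $H_1(\mathrm{Kos})$ maps to a generator of $H_1(\mathrm{Kos}\otimes_A A_{\bar B})$.*

*Proof.* By Lemma 2.3.1, $A_B$ is a Gorenstein quotient of $A$ of codimension two. Thus $H_2=H_3=0$. Koszul self-duality identifies $H_1$ with the line bundle $\mathcal Ext^2(\mathcal O_B,\mathcal O_Y)\otimes\mathcal N^3$.

Symmetrically, $A_{\bar B}=\Lambda[c_1,c_2,c_3]/(\sum\lambda_i'c_i)$. This computes the homology over $A_{\bar B}$, with the defining relation generating $H_1$.

Lift $\lambda_i'$ to $a_i\in A$ of weight zero. Then $\sum a_ic_i=\sum u_jf_j$ with $f_j$ of weight two. Elements of positive weight lie in $(c_1,c_2,c_3)$, so write $f_j=\sum f_{ji}c_i$. The relation
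$$\sum_i\Big(a_i-\sum_ju_jf_{ji}\Big)c_i=0$$
has weight one and lifts the generator.

By graded Nakayama its class generates the line bundle $H_1$. By Lemma 2.3.1(b), it is a $B$-invariant section of $H_1\otimes\mathcal N^{-1}$. ∎

### 2.4. Completions of the Emerton–Gee stack

**Lemma 2.4.1.** *A morphism of finite type algebraic stacks over $\mathcal O/\varpi^a$ that is an equivalence on points valued in finite rings is an isomorphism.*

*Proof.* For algebraic spaces, such a morphism is étale by the infinitesimal criterion. It and its diagonal are surjective, so it is an isomorphism. The hypothesis passes to base changes and diagonals. Apply the case of algebraic spaces to the second diagonal, then to the diagonal, and then to the morphism. ∎

**Proposition 2.4.2.** *The points of $\mathcal X$ with semisimplification $\theta$ form a closed set $Z_\theta$. The completion of $\mathcal X$ along $Z_\theta$ is the $\mathfrak m$-adic completion of $\mathfrak X$.*

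*Proof.* Let $\mathcal G'\subset\mathcal G$ be open and normal. The stack of rank two representations of $\mathcal G/\mathcal G'$ over $\mathcal O/\varpi^a$ maps to some $\mathcal X_c$.

On $\mathcal X_c\otimes\mathcal O/\varpi^a$, consider the Herr $H^2$ of $D\otimes\mathcal O[\mathcal G/\mathcal G'](1)$. By Tate duality, its value on a representation $\rho$ over a finite ring is $\rho_{\mathcal G'}$. Its first Fitting ideal therefore vanishes exactly when $\mathcal G'$ acts trivially. By Lemma 2.4.1, the stack of representations of $\mathcal G/\mathcal G'$ is closed in $\mathcal X$.

For suitable $\mathcal G'$ and $a$, the stack $\mathfrak X\otimes R/\mathfrak m^n$ is closed in that stack, since $A/\mathfrak m^n$ is generated by matrix entries. It is thus closed in $\mathcal X$, with underlying set $Z_\theta$. Its ideal in each $R_x$ with $x\in Z_\theta$ is $\mathfrak m^nR_x$. These ideals are therefore the powers of the one for $n=1$. ∎

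## 3. Representation theory of $\mathrm{GL}_2(\mathbb Q_p)$

### 3.1. Finiteness properties

For an absolutely irreducible smooth $k$-representation $\sigma$ of $KZ$, put $\pi_\sigma=\operatorname{c-Ind}_{KZ}^G\sigma$. Its endomorphism ring is $k[T_p]$. The following facts hold for all $p$ [BL, Br, He].

- **(R1)** $\pi_\sigma$ is $k[T_p]$-torsion free. Every nonzero subrepresentation contains $f\pi_\sigma$ for some nonzero $f\in k[T_p]$. For such $f$, the quotient $\pi_\sigma/f$ is admissible of finite length. The quotient $\pi_\sigma/T_p$ is irreducible and supersingular.
- **(R2)** If $\dim\sigma>1$, then $\pi_\sigma[1/T_p]$ is parabolically induced from an unramified twist, with values in $k[T_p^{\pm1}]$, of a constant character. If $\dim\sigma=1$, then $\pi_\sigma$ embeds $T_p$-linearly in $\pi_{\sigma\otimes\operatorname{Sym}^{p-1}}$ with finite length cokernel.

From now on, “finite length” includes admissibility. Let $\pi_\sigma[u^{\pm1}]$ be the twist of $\pi_\sigma$ by $u^{v(\det)}$. It has $\operatorname{c-Ind}_K^G\sigma$ as a direct summand. A *standard pair* $(\pi',\mathbb T)$ is either
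$$(\pi_\sigma,\ k[T_p])\qquad\text{or}\qquad(\pi_\sigma[u^{\pm1}],\ k[T_p,u^{\pm1}]).$$
In both cases $\pi'$ is finitely generated and $\mathbb T$-flat. Its quotient by a maximal ideal of $\mathbb T$ has finite length.

**Lemma 3.1.1.** *The category $\mathcal A$ is locally noetherian. The finite length representations have the Artin–Rees property in $\mathcal A^{\rm fg}$.*

*Proof.* By (R1), $\pi_\sigma$ is noetherian. It remains so over the index two subgroup $G^0\times p^{\mathbb Z}$, where $G^0=\ker v(\det)$ [MR, §10.1]. The Hilbert basis theorem shows that $\pi_\sigma[u^{\pm1}]$ is noetherian. Dévissage gives the first assertion.

Let $\tau\subset\pi$ have finite length, with $\pi$ finitely generated. Choose a monic polynomial $z$ in the central element $p$ that kills $\tau$. The kernels of the powers of $z$ stabilize, so $z^n\pi\cap\tau=0$ for some $n$. Passing to quotients, we may assume that $z^n\pi=0$, that $\pi$ is filtered by quotients of various $\pi_\sigma$, and that $\tau\subset\pi$ is essential.

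If $\pi$ has infinite length, (R1) gives a finite length $\tau'\supset\tau$ and an embedding $\pi_\sigma\subset\pi/\tau'$. The extension class lies in the finite group $\operatorname{Ext}^1_{KZ}(\sigma,\tau')$, so some nonzero $f(T_p)$ kills it. Then $f\pi_\sigma$ lifts to a subrepresentation meeting $\tau'$ trivially. This contradicts essentiality. ∎

The extended building gives a resolution
$$0\to C_2\to C_1\to C_0\to\mathcal O\to0,\tag{1}$$
whose terms are finite sums of modules $\mathcal O[G/K']$ with $K'\subset K$ open.

**Lemma 3.1.2.** *Let $I\in\mathcal A$ be injective. Then $\operatorname{Ext}^i_G(I,\pi)=0$ for all $\pi\in\mathcal A$ and $i>7$. If $\mathrm{SL}_2(\mathbb Q_p)$ acts trivially on $\pi$, these groups also vanish for $i<3$.*

*Proof.* By (1), it suffices to prove the assertions over $K'$, with $5$ in place of $7$. Choose an open subgroup $K''=K_1\times Z_1$ of $K'$, with $K_1\subset\mathrm{SL}_2$ uniform and $Z_1\simeq\mathbb Z_p$ central.

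Over $K'$, the representation $I$ is a summand of a direct sum of copies of $\mathcal O[[K']]^\vee$. Shapiro's lemma reduces us to the groups $\operatorname{Ext}^i_{\mathcal O[[K'']]}(\pi^\vee,\mathcal O[[K'']])$, computed in compact modules.

This ring has global dimension $5$. If $K_1$ acts trivially, apply Hochschild–Serre. By Poincaré duality, $H^j(K_1,\mathcal O[[K'']])$ vanishes for $j\ne3$. ∎

Let $\mathfrak C$ be the Pontryagin dual of the category of locally finite representations. By Lemma 3.1.1, the dual of a projective $P\in\mathfrak C$ is injective in $\mathcal A$, and hence over $Z$. So, on each block, $P$ is flat over $\Lambda_Z$.

The ring $\Lambda_Z$ is reduced and $\mathcal O$-flat. Thus $P$ embeds in the product of its specializations $P_\delta$ at characters $\delta$ valued in finite extensions $\mathcal O'$ of $\mathcal O$. Consequently:

$(*)$ *Every finite length object of $\mathfrak C$ is a subquotient of a finite sum of finite length objects with central characters valued in such rings $\mathcal O'$.*

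### 3.2. Colmez's constructions

Let $C$ be a coefficient ring killed by $p^a$. Let $D$ be a finitely generated étale $(\varphi,\Gamma)$-module over $C((X))$, and let $\delta:\mathbb Q_p^\times\to C^\times$ be smooth. A *lattice* is a finitely generated $C[[X]]$-submodule that generates $D$. The monoid $B^+=\left(\begin{smallmatrix}\mathbb Z_p\smallsetminus0&\mathbb Z_p\\0&1\end{smallmatrix}\right)$ acts on $D$ as usual. Put
$$\operatorname{Res}_{j+p^n\mathbb Z_p}=(1+X)^j\varphi^n\psi^n(1+X)^{-j}.$$

The element $x=X^{p^{a-1}}$ satisfies $\varphi(x)=x^p$. Given a lattice $\mathfrak M$, choose $h\ge0$ with $x^h\mathfrak M\subset C[[X]]\varphi(\mathfrak M)\subset x^{-h}\mathfrak M$. For $n>h$ we get
$$\varphi(x^n\mathfrak M)\subset x^{n+1}\mathfrak M,\qquad\psi(x^{-n-1}\mathfrak M)\subset x^{-n}\mathfrak M.$$
Put $\mathfrak M_-=x^{h+1}\mathfrak M$ and $\mathfrak M_+=x^{-h-1}\mathfrak M$. Then $\varphi^n(\mathfrak M_-)\to0$, and large powers of $\psi$ carry any given lattice into $\mathfrak M_+$. The same $h$ works after base change.

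**Lemma 3.2.1.** *Let $g_j\in B^+$ be the affine map $y\mapsto j^{-1}-j^{-2}(y-j)$. The sums*
$$\sum_{j\in\mathbb Z_p^\times\bmod p^n}\delta(j)\,g_j\operatorname{Res}_{j+p^n\mathbb Z_p}z$$
*converge uniformly on lattices, independently of representatives. They define a continuous $C$-linear operator $w_\delta$ on $D^{\psi=0}$.*

*Proof.* This is Colmez's estimate. For large $n$, the difference of the sums at levels $n$ and $n+1$ is a sum of terms
$$\delta(j')g_{j'}(1+X)^{j'}\varphi^{n+1}\big((\gamma-1)\psi^{n+1}((1+X)^{-j'}z)\big),\qquad j'\equiv j\bmod p^n.$$
Here $\gamma$ is the conjugate of $g_{j'}^{-1}g_j$ by $y\mapsto j'+p^{n+1}y$. Since $g_j(j')-g_{j'}(j')$ is divisible by $p^{2n}$, we have $\gamma\equiv1\bmod p^{n-1}$.

For $z$ in a given lattice and $n$ large, the argument of $\gamma-1$ lies in $\mathfrak M_+$. By continuity, $(\gamma-1)\mathfrak M_+\subset\mathfrak M_-$. The terms therefore tend uniformly to zero. ∎

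Define
$$\mathbb D=D\boxtimes_\delta\mathbb P^1=\{(z_1,z_2)\in D^2:\operatorname{Res}_{\mathbb Z_p^\times}z_2=w_\delta\operatorname{Res}_{\mathbb Z_p^\times}z_1\},$$
and write $\operatorname{Res}_{\mathbb Z_p}(z_1,z_2)=z_1$. The formulas of [Co, §II.1] attach operators on $\mathbb D$ to generators of $G$. They are universal expressions in $w_\delta$, $\psi$, $\delta$ and the action of $B^+$. They are therefore continuous, $C$-linear, and compatible with morphisms and base change. For $C=\mathcal O'/\varpi^a$ they define an action of $G$.

Extension by zero embeds $D$ in $\mathbb D$, equivariantly for $B^+$. With $\Pi=\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$, we have
$$\mathbb D=D\oplus\Pi D,\qquad\operatorname{Res}_{\mathbb Z_p}\circ\operatorname{diag}(p,1)^{-1}=\psi\circ\operatorname{Res}_{\mathbb Z_p}.$$
As $X$ is invertible on $D$, there are no nonzero $\mathrm{SL}_2(\mathbb Q_p)$-invariants in $\mathbb D$.

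Now let $N=\pi^\vee\in\mathfrak C$ have finite length. Choose a finite $KZ$-stable generating submodule $W\subset\pi$. Let $\pi^+$ be the span of $B^+W$, and put $\pi^-=\Pi\pi^+$. Colmez's functor is
$$D(N)=(\pi^+)^\vee[1/X].$$

It is well defined and exact without a central character, for the following reason. The submodules $\pi^\pm$ come from the two sides of an edge of the tree, so $\pi=\pi^++\pi^-$. Since $\pi$ is finitely presented, the defining relations that cross this edge lie in a fixed ball. Hence $\pi^+\cap\pi^-$ is finite. For $\pi_1\subset\pi$ with $W_1\subset W$, we have
$$\pi_1^+\subset\pi_1\cap\pi^+\subset\pi_1^++(\pi^+\cap\pi^-).$$
This proves independence of $W$ and exactness. Dévissage to irreducibles shows that $(\pi^+)^\vee$ is finite over $\mathcal O[[X]]$ and that $D(N)$ is étale.

Let $\delta$ denote the action of $Z$ on $N$, and let $\beta_0:N\to D(N)$ be the natural map.

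**Proposition 3.2.2.** *The formulas define an action of $G$ on $D(N)\boxtimes_\delta\mathbb P^1$. The map*
$$\beta:N\to D(N)\boxtimes_\delta\mathbb P^1,\qquad z\mapsto\big(\beta_0(z),\beta_0(\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)z)\big)$$
*is well defined and equivariant. It has compact open image and kernel $N^{\mathrm{SL}_2(\mathbb Q_p)}$.*

*Proof.* When $\delta$ takes values in some $\mathcal O'$, the action and the equivariance are [Co, §II.1 and Theorem IV.4.7]. These assertions pass to finite sums and subquotients, so $(*)$ gives them in general.

The map $N\to(\pi^+)^\vee\oplus(\pi^-)^\vee$ is injective with finite cokernel. Thus $\beta$ has compact open image and finite kernel. The group $\mathrm{SL}_2(\mathbb Q_p)$ acts trivially on a finite representation and has no invariants in the target. This identifies the kernel. ∎

Let $\mathbf V(N)$ be the Galois representation attached to $D(N)$, extended to $\mathfrak C$ by inverse limits. This covariant exact functor kills characters and no other irreducible objects. It therefore kills exactly the objects on which $\mathrm{SL}_2(\mathbb Q_p)$ acts trivially.

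It sends duals of supersingular representations to irreducible representations of dimension two. For a character $\chi:T\to C^\times$ with $C$ finite, the definition gives
$$\mathbf V((\operatorname{Ind}_B^G\chi)^\vee)=C^\vee\otimes\big(a\mapsto\chi(\operatorname{diag}(1,a))^{-1}\big).\tag{2}$$
The functor used in [PT] is $\mathbf V\otimes\delta^{-1}$.

### 3.3. Blocks

The blocks $\mathfrak C_\theta$ are indexed by the representations $\theta$ of §2.1 [Pa14]. If $\theta$ is irreducible, the block has one simple object, which is supersingular. Otherwise its simple objects are the constituents of $(\operatorname{Ind}_B^G\chi)^\vee$, where $\chi^{-1}=\bar\chi_1\omega^{-1}\otimes\bar\chi_2$ runs over the orderings of $\theta$. We call $\theta$ *Steinberg* if the block contains a character.

Let $P'$ be a projective envelope of $\bigoplus S^{\oplus\dim\mathbf V(S)}$, where $S$ runs over the simple objects of $\mathfrak C_\theta$.

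Fix a character $\delta$ of $\Lambda_Z$. Paškūnas and Tung [PT, Theorem 1.4 and §1.1] prove the following for every $p$. The functor $\mathbf V$ identifies the block with central character $\delta$, modulo $\ker\mathbf V$, with compact modules over a ring $E_\delta$. This ring is the $\mathcal O'$-torsion free quotient of the Cayley–Hamilton algebra with determinant $\delta\varepsilon$. It is a quotient of $\mathcal O'[[\mathcal G]]$ that acts faithfully on the universal framed deformation with that determinant. In particular $\mathbf V(P'_\delta)\simeq E_\delta$.

**Proposition 3.3.1.** *We have $\mathbf V(P')\simeq E$, $\operatorname{End}(P')^{\rm op}\simeq E$ and $\mathbf V\simeq\operatorname{Hom}(P',-)$ on $\mathfrak C_\theta$.*

*Proof.* By Nakayama's lemma, $\mathbf V(P')$ is generated over $\Lambda_Z[[\mathcal G]]$ by one element $v$. Exactness makes $\mathbf V(P')$ flat over $\Lambda_Z$, so it embeds in $\prod_\delta\mathbf V(P'_\delta)$.

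The image of $v$ in each factor is a free generator over $E_\delta$. Its annihilator is therefore the intersection of the kernels of all $\overline{\mathbb Q}_p$-representations with reduction $\theta$. Proposition 2.2.1 gives $\mathbf V(P')\simeq E$.

Evaluation at $v$ is a map $\operatorname{Hom}(P',-)\to\mathbf V$ between exact functors that commute with inverse limits. It is bijective on simple objects, and hence always. Apply it to $P'$ to get the remaining assertion. ∎

**Lemma 3.3.2.** *If $P\in\mathfrak C_\theta$ is projective, then $\operatorname{Ext}^i_{\mathfrak C}(N,P)=\operatorname{Ext}^i_E(\mathbf VN,\mathbf VP)$ for $i=0,1$.*

*Proof.* The cone of $P'\widehat\otimes^L_E\mathbf VN\to N$ lies in degrees $\le0$, and $\mathbf V$ kills its cohomology. By Lemma 3.1.2, its derived Hom into $P$ lies in degrees $\ge3$. ∎

### 3.4. Resolving principal series

**Proposition 3.4.1.** *For reducible $\theta$ there is an exact sequence*
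$$0\to P'\to P''\to\mathsf I\to0$$
*in $\mathfrak C_\theta$, where $P''$ is projective, $P'\oplus P''$ is a generator, and $\mathbf V(\mathsf I)\simeq E/J$.*

*Proof.* Let $I_\chi$ be the injective envelope of $\chi$ among smooth $T$-representations. Take $\mathsf I=\bigoplus_\chi(\operatorname{Ind}_B^GI_\chi)^\vee$, with $\chi$ as in §3.3. Formula (2) identifies $\mathbf V(\mathsf I)$ with $\Lambda=E/J$.

Put $I=I_\chi[\varpi]$. For irreducible $\pi$ we have
$$\operatorname{Ext}^i_G(\pi,\operatorname{Ind}_B^GI_\chi)=\operatorname{Ext}^i_{k[B]}(\pi,I).$$

Let $B_1=(B\cap K)Z$. The set $B/B_1$ is the set of balls in $\mathbb Q_p$. On $k[B/B_1]$ consider the two injective endomorphisms
$$[b]\mapsto[b]-[\text{parent of }b],\qquad[b]\mapsto[b]-\sum[\text{children of }b].$$
Their cokernels are $k$ and $\mathcal S=C_c^\infty(\mathbb Q_p,k)$.

The groups $H^i(B_1,I)$ are the $(T\cap B_1)$-invariants of $I\otimes H^i(\mathbb Z_p,k)$. The parent operator is restriction composed with conjugation. It kills $H^1$, and on $H^0$ it is the action of a generator of $T/(T\cap B_1)$. The children operator is corestriction composed with conjugation. It kills $H^0$, and on $H^1$ it is the action of such a generator.

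Injectivity of $I$ now gives, for every character $\eta$ of $T$,
$$R\operatorname{Hom}_B(\eta,I)=\operatorname{Hom}_T(\eta,I),\qquad R\operatorname{Hom}_B(\mathcal S\otimes\eta,I)=\operatorname{Hom}_T(\eta\alpha,I)[-1],$$
where $\alpha$ is a fixed character. (Compare the derived Jacquet modules in [Hey].)

Over $B$, a twist of the Steinberg representation is some $\mathcal S\otimes\eta$. An irreducible principal series is an extension of a character by some $\mathcal S\otimes\eta$. In either case $\eta$ determines the representation.

Hence the minimal injective resolution of $\operatorname{Ind}_B^GI_\chi$ has length one. Its last term is the envelope of a single infinite dimensional irreducible, which determines $\chi$. The block has as many such irreducibles as there are characters $\chi$. So the sum of the last terms is $P'^\vee$.

Every character in the block is the socle of some $\operatorname{Ind}_B^G\chi$. Its envelope therefore occurs in the first term. ∎

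For irreducible $\theta$ put $P''=0$. In all cases put
$$P=P'\oplus P'',\qquad H=\operatorname{End}(P)^{\rm op},$$
and let $e\in H$ be the projector onto $P'$. The functor $\operatorname{Hom}(P,-)$ identifies $\mathfrak C_\theta$ with compact left $H$-modules, and $eHe=E$.

The ring $H$ is flat over $\Lambda_Z$. Its quotient $H/HeH$ is finite over $\Lambda_Z$, because it describes representations of $G/\mathrm{SL}_2(\mathbb Q_p)$, in which $Z$ has image of finite index.

For $\pi\in\mathcal A^{\rm fg}$ define the right $H$-module
$$M(\pi)=\operatorname{Hom}_G(\pi,P^\vee)^\vee.$$
This functor is exact. Its values are finitely generated, since $\operatorname{Hom}_G(\pi,\operatorname{soc}P^\vee)$ is finite. If $\pi$ has finite length and lies in the block, then $M(\pi)e=\mathbf V(\pi^\vee)^\vee$.

## 4. The tensor kernel on a block

### 4.1. The sheaf and its higher Exts

If $\theta$ is irreducible, put $\mathfrak W=V$. The results about $\mathfrak W$ in this section are then immediate from $H=E=M_2(R)$. In their proofs we assume that $\theta$ is reducible.

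Put $\mathcal E=R\nu_*\mathcal L_2$. The ideal of $\mathfrak X_B$ is a quotient of $\mathcal N^{\oplus3}$. Moreover $\mathcal N\mathcal L_2=\mathcal L_1$, and both $R^1q_*\mathcal L_1$ and $R^1q_*\mathcal L_2$ vanish. So $\mathcal E$ is a sheaf, and $V=q_*\mathcal L_2\to\mathcal E$ is onto. Define
$$Q=\ker(V\to\mathcal E),\qquad\mathfrak W=V\oplus Q.$$

**Lemma 4.1.1.** (a) *$R\operatorname{Hom}(V,\mathcal E)=\Lambda$ and $R\operatorname{Hom}(V,Q)=J$.*

(b) *$Q$ is a quotient of $V^3$. In particular $Q=JV$.*

(c) *$R\mathcal Hom(\mathcal E,\mathcal O_{\mathfrak X})=(R\nu_*\mathcal L_1^{-1})[-1]=\mathcal E\otimes\det^{-1}[-1]$. In particular $Q$ is maximal Cohen–Macaulay, hence reflexive.*

*Proof.* (a) Lemma 2.3.1(b) gives the first formula, with the canonical map as generator. The induced map $E\to\Lambda$ is $\chi_2$. The second formula follows from Proposition 2.2.1.

(b) Let $Z_1$ be the sheaf of $1$-cycles of $\mathrm{Kos}$. Since $Rq_*\mathcal L_1=0$, we have $Q=R^1q_*(Z_1\otimes\mathcal L_2)$. By Lemma 2.3.2, there is a map $(\mathcal L_1\mathcal N)^{\oplus3}\to Z_1\otimes\mathcal L_2$ with cokernel $\mathcal O_B\otimes\mathcal L_1$. This cokernel has no $R^1q_*$, and $R^1q_*(\mathcal L_1\mathcal N)=V$.

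(c) Lemma 2.3.2 gives $\mathcal Ext^2(\mathcal O_B,\mathcal O_Y)=\mathcal O_B\otimes\mathcal N^{-2}$. Hence $\nu^!\mathcal O=\mathcal N^{-1}[-1]$. Apply Grothendieck duality. ∎

For a sheaf $\mathcal F$ on $\mathfrak X$ put
$$\mathbf K_n(\mathcal F)=R\Gamma(Y,\mathrm{Kos}\otimes\mathcal L_1^{-1}\mathcal N^{-n}\otimes q^*\mathcal F).$$

**Lemma 4.1.2.** *For $n\ge2$ we have $\mathbf K_n(V)=\mathbf K_n(\mathcal E)=0$. Moreover $\mathbf K_1(V)=\Lambda[1]$. The complex $\mathbf K_1(\mathcal E)$ lies in degrees $-2,-1$, and $\mathbf K_1(V)\to\mathbf K_1(\mathcal E)$ is bijective on $H^{-1}$.*

*Proof.* For $V$, the two homology sheaves of $\mathrm{Kos}$ contribute modules generated in weights $\{-n,-n-1\}$ and $\{1-n,-n\}$. Lemma 2.3.1(b) gives the claims about $\mathbf K_n(V)$. A generator for $n=1$ is the generator of $H_1(\mathrm{Kos})$ tensored with the inclusion $\mathcal L_1\to V$.

By flat base change, $\mathbf K_n(\mathcal E)$ is computed on $Y\times_{\mathfrak X}\mathfrak X_B$. This classifies a line $\mathcal L_1$ and a stable line $\mathcal L_1'$. The coefficient sheaf is $V/\mathcal L_1'$.

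The diagonal $\mathcal L_1=\mathcal L_1'$ is a Cartier divisor isomorphic to $\mathfrak X_B$, with normal bundle $\mathcal N^{-1}$. Cohomology supported on it is filtered by sums of terms
$$R\Gamma(\mathfrak X_B,\mathcal N^{j-n-1-i})[j-1],\qquad0\le j\le3,\quad i\ge1.$$
These vanish for $n\ge2$. For $n=1$ only $(j,i)=(3,1)$ survives, and it gives $\Lambda[2]$.

The complement of the diagonal is $[\operatorname{Spec}A_{\bar B}/T]$, where $V/\mathcal L_1'\simeq\mathcal L_1$. Its contribution is $(\mathrm{Kos}\otimes A_{\bar B}\otimes\mathcal N^{-n})^T$. By Lemma 2.3.2, this is zero for $n\ge2$ and $\Lambda[1]$ for $n=1$. The last assertion of that lemma shows that the generator of $H^{-1}\mathbf K_1(V)$ maps to a generator here. The localization triangle finishes the proof. ∎

**Theorem 4.1.3.** *We have $\operatorname{Ext}^i_{\mathfrak X}(\mathfrak W,\mathfrak W)=0$ for $i>0$. For reducible $\theta$, we also have $\mathbf K_n(\mathfrak W)=0$ for $n\ge2$ and $\mathbf K_1(\mathfrak W)=R\operatorname{Hom}(\mathcal E,\mathfrak W)[2]$.*

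*Proof.* Put $\mathcal E_m=R\nu_*(\mathcal L_2\mathcal N^m)$ and $\mathcal K_m=Rq_*(\mathrm{Kos}\otimes\mathcal L_2\mathcal N^m)$. Lemma 2.3.2 gives triangles
$$\mathcal E_{m+1}[1]\to\mathcal K_m\to\mathcal E_m.$$
Duality for $q$ and self-duality of $\mathrm{Kos}$ give $R\operatorname{Hom}(\mathcal K_m,\mathcal F)=\mathbf K_{m+1}(\mathcal F)[-2]$.

Let $\mathcal F$ be $V$, $\mathcal E$ or $Q$. For $m\ge1$, Lemma 4.1.2 shows that
$$R\operatorname{Hom}(\mathcal E_m,\mathcal F)\simeq R\operatorname{Hom}(\mathcal E_{m+1},\mathcal F)[-2].$$
Each $R\operatorname{Hom}(\mathcal E_m,\mathcal F)$ lies in degrees $\ge-1$. Iterating shows that it vanishes for $m\ge1$. Hence $R\operatorname{Hom}(\mathcal E,\mathcal F)=\mathbf K_1(\mathcal F)[-2]$.

By Lemma 4.1.2, $R\operatorname{Hom}(\mathcal E,V)$ and $R\operatorname{Hom}(\mathcal E,Q)$ therefore lie in degree $1$. Since $R\operatorname{Hom}(V,\mathfrak W)$ lies in degree $0$, so does $R\operatorname{Hom}(Q,\mathfrak W)$. ∎

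### 4.2. The endomorphism algebra

**Theorem 4.2.1.** *There is an isomorphism $H\simeq\operatorname{End}_{\mathfrak X}(\mathfrak W)$ taking $e$ to the projector onto $V$ and inducing the identity on $E$. In particular $H$ is finite over $R$.*

*Proof.* Absolutely irreducible points are dense. So some $r\in\ker(R\to\Lambda)$ is a nonzerodivisor on $A$. Since $Q=JV$, we have
$$J^\dagger:=\operatorname{Hom}(Q,V)=\{y\in E[1/r]:yJ\subset E\}.$$
By Lemma 4.1.1(c),
$$J^\dagger/E=\operatorname{Ext}^1(\mathcal E,V)=H^0(\mathfrak X_B,\mathcal L_1^{-1}\otimes V)=\Lambda.$$
Here $E$ acts on the left through $\chi_1$. Thus $J^\dagger/E$ is free of rank one over $E/J$ on the left, and $JJ^\dagger\subset E$.

The anti-involution $\iota(y)=\operatorname{tr}y-y$ preserves $E$ and $J$. We obtain
$$J^\dagger\subset\{y:Jy\subset E\}=\iota(J^\dagger),$$
and applying $\iota$ gives equality. It follows that $J^\dagger/E=\operatorname{Ext}^1_E(E/J,E)$, with Ext taken in left modules. This bimodule is free of rank one over the commutative ring $E/J$ on each side. Its left and right generators therefore coincide.

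Apply $\mathbf V$ to Proposition 3.4.1. This gives an extension $0\to E\to\mathbf V(P'')\to E/J\to0$, whose class is represented by some $y\in J^\dagger$. Since $P''$ is projective, the original class generates $\operatorname{Ext}^1(\mathsf I,P')$ under $\operatorname{End}(P')$. By Lemma 3.3.2, $y$ generates $J^\dagger/E$ on the right, and hence on the left. Therefore
$$\mathbf V(P'')\simeq E+Ey=J^\dagger,\qquad\mathbf V(P)\simeq\operatorname{Hom}(\mathfrak W,V).$$

The class $y$ also gives a map $V^*\to\mathcal Ext^1(\mathcal E,\mathcal O_{\mathfrak X})=\mathcal E\otimes\det^{-1}$. As a generator of $\operatorname{Hom}(V,\mathcal E)$, this map is onto. So $Q^*$ is generated by the functionals coming from the inclusion $Q\to V$ and from $y$. By reflexivity, $Q=\{v\in V:yv\in V\}$. Equivalently,
$$\mathfrak W=\mathcal Hom_E(\mathbf V(P),V).$$
Taking $\operatorname{Hom}(\mathfrak W,-)$ gives $\operatorname{End}(\mathfrak W)=\operatorname{End}_E(\mathbf VP)^{\rm op}$. This is $H$ by Lemma 3.3.2. ∎

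### 4.3. Flat dimension and its consequences

**Theorem 4.3.1.** *The $A$-module underlying $\mathfrak W$ has flat dimension at most one over $H$.*

*Proof.* Put $\Phi_n=R\Gamma(Y,\mathcal L_1^{-1}\mathcal N^{-n}\otimes\mathfrak W)$. Then $\Phi_{-1}=0$ and $\Phi_{-2}=\Phi_0[-1]$. For $n\ge0$,
$$\Phi_n=R\Gamma(\mathfrak X,\operatorname{Sym}^{2n+1}V^*\otimes\det{}^n\otimes\mathfrak W).$$
In particular $\Phi_0=He$ is projective. The complex $\mathbf K_n(\mathfrak W)$ is the totalization of
$$\Phi_{n-3}\to\Phi_{n-2}^3\to\Phi_{n-1}^3\to\Phi_n.$$

For $n=1$, the projection to $\Phi_{-2}[3]$ is dual to $V\to\mathcal K_0$. By Theorem 4.1.3 it is the natural map $R\operatorname{Hom}(\mathcal E,\mathfrak W)[2]\to R\operatorname{Hom}(V,\mathfrak W)[2]$. Its fibre is $H(1-e)[1]$. So $\Phi_1$ is a module, and there is an exact sequence
$$0\to H(1-e)\to\Phi_0^3\to\Phi_1\to0.$$

For $n\ge2$ the totalization is acyclic. Inductively $\Phi_n$ lies in degrees $\le0$. It also lies in degrees $\ge0$, so it is a module.

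Thus $\Phi=\bigoplus_{n\ge0}\Phi_n$ is a graded module over $H[c_1,c_2,c_3]$. Its only Koszul homology is $H_0=He$, in graded degree $0$, and $H_1=H(1-e)$, in graded degree $1$. Graded Nakayama gives an exact sequence
$$0\to H(1-e)[c_1,c_2,c_3]\to He[c_1,c_2,c_3]\to\Phi\to0.$$
Every $\Phi_n$ with $n\ge0$ therefore has projective dimension at most one.

The underlying module of $\mathfrak W$ is $H^0(\mathfrak X,\mathcal O[\mathrm{GL}_2]\otimes\mathfrak W)$. Filter each homogeneous part of $\mathcal O[\mathrm{GL}_2]$ by powers of the determinant. The graded pieces are sums of modules $\operatorname{Sym}^mV^*\otimes\det^j$. Such a piece contributes $\Phi_j$ if $m=2j+1$. Otherwise it contributes nothing, because the centre acts nontrivially. So $\mathfrak W$ has an exhaustive increasing filtration by sums of the $\Phi_n$. ∎

**Proposition 4.3.2.** *Let $\pi\in\mathcal A^{\rm fg}$, and let $\tau$ have finite length in the block of $\theta$. Then*
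$$R\operatorname{Hom}_G(\pi,\tau)\xrightarrow{\sim}R\operatorname{Hom}_{\mathfrak X}\big(M(\pi)\otimes_H^L\mathfrak W,\ M(\tau)\otimes_H^L\mathfrak W\big).$$
*The same holds in $\mathcal A_\zeta$, with $\mathfrak X$ replaced by its fixed determinant substack.*

*Proof.* Since $H$ is noetherian, $\tau$ has an injective resolution by finite sums of copies of $P^\vee$. Extend $M$ to locally finite representations by colimits. Then $M(P^\vee)=H^\vee$ is injective, and $\operatorname{Hom}_H(M(\pi),H^\vee)=\operatorname{Hom}_G(\pi,P^\vee)$. Hence
$$R\operatorname{Hom}_G(\pi,\tau)=R\operatorname{Hom}_H(M(\pi),M(\tau)).$$

Resolve $M(\pi)$ by finite free modules. It remains to show that the cone $c(N)$ of
$$N\to R\operatorname{Hom}(\mathfrak W,N\otimes_H^L\mathfrak W)$$
vanishes for $N=M(\tau)$.

By Theorems 4.1.3 and 4.2.1, $c(H)=0$. Taking filtered colimits gives $c(N)=0$ for flat $N$, and hence for $N$ of finite flat dimension. For a finitely generated left module $N'$, we have $\operatorname{Tor}_i^H(H^\vee,N')=\operatorname{Ext}^i_H(N',H)^\vee$. This vanishes for $i>7$ by Lemma 3.1.2. So $c(H^\vee)=0$.

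If $N_n$ is the $n$th cosyzygy of $M(\tau)$, it follows that $c(M(\tau))=c(N_n)[-n]$. Theorem 4.3.1 puts $c(N_n)$ in degrees $\ge-1$. As $n$ is arbitrary, $c(M(\tau))=0$.

For the fixed determinant version, specialize $\Lambda_Z\to\mathcal O$ at $\zeta^{-1}$ and denote base change by a subscript $\zeta$. The rings $A$, $H$ and $\Lambda$ are $\Lambda_Z$-flat. The locus $\chi_1=\chi_2\varepsilon$ has codimension two in the Cohen–Macaulay ring $\Lambda_\zeta$, so $\ell$ remains a nonzerodivisor. Thus $\mathcal O\otimes^L_{\Lambda_Z}\mathcal E$ is a sheaf, and $\mathcal O\otimes^L_{\Lambda_Z}\mathfrak W=\mathfrak W_\zeta$.

For an $H_\zeta$-module $N$, we deduce
$$N\otimes^L_{H_\zeta}\mathfrak W_\zeta=N\otimes_H^L\mathfrak W,\qquad R\operatorname{Hom}_{\mathfrak X_\zeta}(\mathfrak W_\zeta,-)=R\operatorname{Hom}_{\mathfrak X}(\mathfrak W,-).$$
So the cone $c(N)$ is unchanged. The first paragraph applies with $P_{\zeta^{-1}}$ and $H_\zeta$. ∎

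### 4.4. Compact inductions

Let $(\pi',\mathbb T)$ be a standard pair. Since $M(\pi')$ is finite over $R$, it is the direct sum of its completions $M_{\mathfrak n}$ at finitely many maximal ideals of $\mathbb T$. Each is finite free over $\widehat{\mathbb T}=\widehat{\mathbb T}_{\mathfrak n}$, because $\pi'$ is $\mathbb T$-flat and $\pi'/\mathfrak n$ has finite length.

By (R1), (R2) and (2), a nonzero $M_{\mathfrak n}e$ has rank two if $T_p\in\mathfrak n$ and rank one otherwise. These cases correspond to irreducible and reducible $\theta$.

**Proposition 4.4.1.** *We have $\operatorname{Tor}_1^H(M(\pi'),\mathfrak W)=0$.*

*Proof.* We may take $\theta$ reducible and consider one summand $M=M_{\mathfrak n}$. The algebra $E$ acts on $Me\simeq\widehat{\mathbb T}$ through a character. Together with the determinant, this character defines a finite map $\Lambda\to\widehat{\mathbb T}$ through which $E$ acts by $\chi_2$. Let $\mathbb F$ be the fraction field of $\widehat{\mathbb T}$.

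The ring $\widehat{\mathbb T}$ is not finite over $\Lambda_Z$, since $Z$ acts through $k[u^{\pm1}]$. This has two consequences.

1. The equality $\chi_1=\chi_2\varepsilon$ fails over $\mathbb F$. Otherwise $\chi_2^2$ would be the central character, and the image of $\Lambda$ would be finite over $\Lambda_Z$.
2. A module over $\widehat{\mathbb T}\otimes H^{\rm op}$ that is finite over $H$ and killed by $e$ is $\widehat{\mathbb T}$-torsion. Indeed, it is finite over $H/HeH$, and so over $\Lambda_Z$.

Put $\mathcal M=\operatorname{Hom}(\mathfrak W,\mathcal E)$. The sequence $0\to(1-e)H\to eH\to\mathcal M\to0$ gives $\mathcal M\otimes_H^L\mathfrak W=\mathcal E$. Also $\mathcal Me=\Lambda$.

By (2) in the list, both $M$ and $\widehat{\mathbb T}\otimes_\Lambda^L\mathcal M$ become isomorphic to $Me\otimes_EeH$ after tensoring with $\mathbb F$. Hence
$$\mathbb F\otimes_{\widehat{\mathbb T}}M\otimes_H^L\mathfrak W\simeq\mathbb F\otimes_\Lambda^L\mathcal E=R\nu_*(\mathbb F\otimes_\Lambda^L\mathcal L_2).$$
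By (1) in the list, $\ell\ne0$ in $\mathbb F[u_1,u_2,u_3]$. So the right side lies in degrees $\ge0$, and $\operatorname{Tor}_1^H(M,\mathfrak W)$ is $\widehat{\mathbb T}$-torsion.

By Theorem 4.3.1, $\operatorname{Tor}_1^H(-,\mathfrak W)$ is left exact. Since $M$ is torsion free, so is this Tor group. It therefore vanishes. ∎

## 5. Sheaves on the Emerton–Gee stack

### 5.1. The minimal lattice

Let $D\in\mathcal X(C)$ for a coefficient ring $C$, and form $\mathbb D$ using $\delta=\delta_D$.

**Proposition 5.1.1.** *Colmez's formulas define an action of $G$ on $\mathbb D$. There is a smallest $G$-stable open submodule $L(D)$, and it is bounded. If $C$ is finite local and $D$ corresponds to $\rho$, then*
$$L(D)=\beta(P'\otimes_E\rho).$$

*Proof.* First let $C$ be finite local. The object $N=P'\otimes_E\rho$ corresponds to the finite module $He\otimes_E\rho$, so it has finite length. It satisfies $\mathbf V(N)=\rho$. Proposition 3.2.2 gives the action and a compact open stable submodule $\beta(N)$.

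Every finite quotient of $N$ is killed by $\mathbf V$, and so is zero. Thus $\beta(N)$ has no proper open stable submodule. Intersecting with any other open stable submodule shows that it is the smallest one.

In general, $\mathbb D$ embeds in the product of its base changes to the finite local quotients of $C$. The group relations therefore hold.

Let $L(D)$ be the $G$-span of $\mathfrak M_-\subset D$. It contains $\mathfrak M_-\oplus\Pi\mathfrak M_-$, so it is open. Every open stable submodule contains $\varphi^n(\mathfrak M_-)$ for large $n$, and hence contains $\mathfrak M_-$. So $L(D)$ is smallest. It maps onto the corresponding module over any quotient of $C$.

Over a finite quotient, $\operatorname{Res}_{\mathbb Z_p}L(D)$ is bounded and $\psi$ is surjective on it. It therefore lies in the image of $\mathfrak M_+$.

Embed $D$ as a direct summand of $C((X))^r$, with $\mathfrak M_+\subset X^{-m}C[[X]]^r$. For $z\in L(D)$, the coefficients of $\operatorname{Res}_{\mathbb Z_p}z$ below degree $-m$ vanish in every finite quotient of $C$. Hence they vanish. Applying this also to $\Pi^{-1}z$ proves boundedness. ∎

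For $\pi\in\mathcal A^{\rm fg}$ put
$$F_C(\pi)=(L(D)\otimes_{\mathcal O}\pi)_G.$$
These are ordinary coinvariants, with no completion. The functor is right exact in $\pi$.

**Lemma 5.1.2.** *The $C$-module $F_C(\pi)$ is finitely generated. For any ideal $\mathfrak a$, the surjections $F_C(\pi)/\mathfrak a^n\to F_{C/\mathfrak a^n}(\pi)$ form an isomorphism of pro-systems.*

*Proof.* Write $L=L(D)$. If a finite $K$-module $W$ generates $\pi$, then $F_C(\pi)$ is a quotient of $(L\otimes W)_K$. For large $s$, the element $\left(\begin{smallmatrix}1&p^s\\0&1\end{smallmatrix}\right)$ and its conjugate by $\Pi$ act trivially on $W$. So the submodule $\varphi^s(X)\mathfrak M_-\oplus\Pi\varphi^s(X)\mathfrak M_-$ dies in these coinvariants. By boundedness, the quotient of $L$ by this submodule is finite over $C$.

For the second assertion, it suffices to find $c$ with $L\cap\mathfrak a^n\mathbb D\subset\mathfrak a^{n-c}L$. Identify $\mathbb D$ with $D^2$ and embed it as a direct summand of $C((X))^{2r}$. Choose lattices $\mathfrak M_1\subset L\subset\mathfrak M_2\subset X^{-m}C[[X]]^{2r}$.

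Artin–Rees over $C[[X]]$ gives $L\cap\mathfrak a^n\mathbb D\subset\mathfrak a^{n-c}\mathfrak M_2$. Artin–Rees over $C$, applied to $L/\mathfrak M_1\subset\mathfrak M_2/\mathfrak M_1$, then puts this intersection in
$$\mathfrak a^{n-2c}L+(\mathfrak M_1\cap\mathfrak a^{n-2c}\mathfrak M_2).$$
A final application over $C[[X]]$ puts the last term in $\mathfrak a^{n-3c}\mathfrak M_1$. ∎

For an $A$-algebra $C$, let $\mathfrak W_C^\flat$ be the image of
$$\mathfrak W_C\to\operatorname{Hom}_E(eH,V_C)\subset V_C^3.$$
The inclusion uses three generators of the $E$-module $eH=\operatorname{Hom}(\mathfrak W,V)$. Formation of $\mathfrak W^\flat_C$ commutes with flat base change. By Artin–Rees, if $C$ is noetherian then
$$\{\mathfrak W_C^\flat/\mathfrak a^n\}_n\to\{\mathfrak W^\flat_{C/\mathfrak a^n}\}_n\ \text{ is a pro-isomorphism.}\tag{3}$$
We have $\mathfrak W_C^\flat=\mathfrak W_C$ when $C$ is $A$-flat. The equality holds for all $C$ when $\theta$ is not Steinberg. In that case $H=HeH$, so the composite $He\otimes_EV_C\twoheadrightarrow\mathfrak W_C\to\operatorname{Hom}_E(eH,V_C)$ is bijective.

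**Lemma 5.1.3.** *For a finite local ring $C$ with residual semisimplification $\theta$, we have*
$$F_C(\pi)=M(\pi)\otimes_H\mathfrak W_C^\flat.$$

*Proof.* By Proposition 5.1.1, $L=L(D)$ is the quotient of $P'\otimes_EV_C$ by its $\mathrm{SL}_2(\mathbb Q_p)$-invariants. It has no such invariants itself. So $\operatorname{Hom}(P,L)$ is the image of
$$He\otimes_EV_C\to\operatorname{Hom}_E(eH,V_C).$$
By Lemma 4.1.1(b), this image is $\mathfrak W_C^\flat$.

The relations defining $(L\otimes W)_K$ contain an open submodule, as in Lemma 5.1.2. Thus
$$F_C(\pi)=\operatorname{Hom}_G(\pi,L^\vee)^\vee=M(\pi)\otimes_H\operatorname{Hom}(P,L).$$
The second equality holds because both sides are right exact in $L$ and agree for $P$. ∎

These two lemmas and (3) show that the completion of $F_C(\pi)$ at a maximal ideal is $M(\pi)\otimes_H\mathfrak W^\flat_{\widehat C}$. Hence $F_C(\pi)$ commutes with flat base change of coefficient rings. By smooth descent, it defines a coherent sheaf $F_{\mathcal Z}(\pi)$ on every closed algebraic substack $\mathcal Z\subset\mathcal X$.

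### 5.2. Families of extensions

Let $(\pi',\mathbb T)$ be a standard pair. Put
$$S_1=\operatorname{Spec}\mathbb T[1/T_p],\qquad S_0=\operatorname{Spec}\mathbb T/T_p.$$
There are families $\mathcal R_i$ of $(\varphi,\Gamma)$-modules over $S_i$ whose fibre at $\mathfrak n$ is $\mathbf V((\pi'/\mathfrak n)^\vee)$.

The family $\mathcal R_0$ is an unramified twist of a fixed irreducible representation of dimension two. The family $\mathcal R_1$ is the character given by (R2) and (2). Its completion at $\mathfrak n$ is the $\widehat{\mathbb T}$-dual of $M_{\mathfrak n}e$. For $\dim\sigma=1$, this last statement follows from the embedding in (R2).

Let $\mathcal R_1'$ be the character for which $\varepsilon^{-1}\mathcal R_1\mathcal R_1'$ is the inverse central character of $\pi'$. Let $\mathcal Y_1$ be the stack over $S_1$ of extensions
$$0\to\mathcal R_1'\otimes\mathcal L_1\to D\to\mathcal R_1\otimes\mathcal L_2\to0,$$
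where the $\mathcal L_i$ are line bundles. Put $\mathcal Y_0=S_0\times B\mathbb G_m$, carrying the module $\mathcal R_0\otimes\mathcal L_2$.

Represent the Herr complex of $\mathcal R_1'\mathcal R_1^{-1}$ by finite projective modules $C^0\to C^1\to C^2$. Then
$$\mathcal Y_1=[Z^1/(C^0\rtimes\mathbb G_m^2)],\tag{4}$$
where $Z^1$ is the scheme of cocycles. Both $\mathcal Y_i$ are of finite type, so both map to some $\mathcal X_c$.

**Proposition 5.2.1.** *For $\pi\in\mathcal A^{\rm fg}$ and a point $x$ of $\mathcal X$, the module*
$$\widehat F_x(\pi):=M(\pi)\otimes_H\mathfrak W_{R_x}$$
*is killed by a power of $\mathcal IR_x$.*

*Proof.* By right exactness, we may take $\pi=\pi_\sigma[u^{\pm1}]$ and consider one summand $M_{\mathfrak n}$. Its contribution is a quotient of $M_{\mathfrak n}e\otimes_EV_{R_x}$.

View the latter as a module over the finite $R_x$-algebra generated by $\widehat{\mathbb T}$, and let $\mathbb P$ be its scheme of rank one quotients. Then $\mathbb P$ is proper over $R_x$, and its image contains the support in question.

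Let $\widehat{\mathcal R}$ be the $\widehat{\mathbb T}$-dual of $M_{\mathfrak n}e$. A point of $\mathbb P$ valued in a finite local ring gives a Galois representation $\rho$ with the determinant prescribed by $\pi$. It also gives a residually nonzero map from $\rho$ to a specialization of $\widehat{\mathcal R}$. This map is onto, because $\widehat{\mathcal R}$ is residually irreducible.

It suffices to show that all these $\rho$ lie in one $\mathcal X_c$. Indeed, $\mathcal I^c$ then vanishes on $\mathbb P$.

If $T_p\notin\mathfrak n$, then $\rho$ comes from $\mathcal Y_1$, and we are done.

If $T_p\in\mathfrak n$, then $\rho$ is a specialization of $\widehat{\mathcal R}$. After a twist, write $\sigma=\operatorname{Sym}^rk^2$. Lift $\pi_\sigma$ to $\operatorname{c-Ind}_{KZ}^G\operatorname{Sym}^r\mathcal O^2$, with its Hecke operator. Applying $\mathbf V$ to its quotients by powers of $(\varpi,T_p)$ gives a rank two family over $\mathcal O[[T_p]]$. The representation $\widehat{\mathcal R}$ is an unramified twist of the reduction of this family.

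By [BB], as interpreted through $\mathbf V$ in [Co], all but finitely many characteristic zero specializations are crystalline with the same Hodge–Tate weights. The family therefore factors through a crystalline substack. Its special fibre is algebraic of finite type. The product of this special fibre with $\mathbb G_m$ maps, by unramified twisting, into some $\mathcal X_c$. ∎

### 5.3. Coherence and completion

**Theorem 5.3.1.** *For $\pi\in\mathcal A^{\rm fg}$, the surjections $F_{\mathcal X_{n+1}}(\pi)\to F_{\mathcal X_n}(\pi)$ are bijective for large $n$. Let $F^0(\pi)\in\operatorname{Coh}\mathcal X$ be the common value. Its completion along $Z_\theta$ is naturally isomorphic to the $\mathfrak m$-adic completion of $M(\pi)\otimes_H\mathfrak W$.*

*Proof.* The completion of $F_{\mathcal X_n}(\pi)$ at $x$ is $M(\pi)\otimes_H\mathfrak W^\flat_{R_x/\mathcal I^n}$. By Proposition 5.2.1 and (3), the surjection onto it from $\widehat F_x(\pi)$ is bijective for $n$ at least some $n(x)$. We must bound $n(x)$ uniformly. By right exactness, it suffices to treat $\pi=\operatorname{c-Ind}_K^GW$.

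Let $\Sigma_n$ be the support of $\mathcal I^nF_{\mathcal X_{n+1}}(\pi)$. The closed sets $\Sigma_1\cap\dots\cap\Sigma_n$ stabilize, say at $n_0$. At a non-Steinberg point, the completed stalk of $F_{\mathcal X_n}(\pi)$ is $\widehat F_x(\pi)/\mathcal I^n$. Such a point lies outside the stable intersection. Nakayama's lemma gives $n(x)\le n_0$.

Now fix a Steinberg $\theta$, and let $C$ be the $\mathfrak m$-adic completion of $A$. The finite $C$-module $M(\pi)\otimes_H\mathfrak W_C$ is killed by a power of $\mathcal IC$, as can be checked at maximal ideals. Applying (3) over $C$ bounds $n(x)$ on $Z_\theta$.

Up to unramified twist over $\bar k$, there are finitely many Steinberg $\theta$. Twisting by the Teichmüller lift of such a character preserves every $\mathcal X_n$. It twists $L(D)$ by an unramified character of the determinant, and it leaves $\pi$ unchanged. So it preserves $n(x)$. This proves stabilization.

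For the comparison, put $A_n=A/\mathfrak m^n$. The $E$-module $V_{A_n}$ is the union of its finite submodules $\rho'$. The maps
$$P'\otimes_E\rho'\xrightarrow{\ \beta\ }L(D(\rho'))\longrightarrow L(D(V_{A_n}))$$
give a map $M(\pi)e\otimes_EV_{A_n}\to F_{A_n}(\pi)$. It is natural in $\pi$, $A_n$-linear, and compatible with base change.

By Proposition 2.4.2 and Lemma 5.1.2, these maps assemble into a map of coherent sheaves on the formal completion,
$$(M(\pi)e\otimes_EV)^\wedge\longrightarrow F^0(\pi)^\wedge.$$
On each $R_x$ it is the natural surjection onto $\widehat F_x(\pi)$, by Lemma 5.1.3. It is therefore surjective, with the same kernel as the surjection onto $(M(\pi)\otimes_H\mathfrak W)^\wedge$. ∎

## 6. Fully faithful embeddings of derived categories

### 6.1. The derived functor

Let $\mathcal A^0\subset\mathcal A^{\rm fg}$ consist of the $\pi$ such that $\operatorname{Tor}_1^H(M(\pi),\mathfrak W)=0$ for all $\theta$, over all finite extensions of $\mathcal O$. By Theorem 4.3.1, it is closed under extensions and subobjects. By Proposition 4.4.1, it contains the compact inductions of finite $K$-modules.

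Every object of $\mathcal A^{\rm fg}$ thus has a two-term resolution in $\mathcal A^0$, and $D^b(\mathcal A^0)=D^b(\mathcal A^{\rm fg})$. By Theorem 5.3.1, $F^0$ is exact on $\mathcal A^0$. It induces the functor $F$. Properties (a)–(c) of Theorem 1.2.1 follow from the construction.

If $\pi$ has central character $\zeta$, then $\delta_D(z)\zeta(z)-1$ kills the coinvariants. So $F^0(\pi)$ is a sheaf on $\mathcal X_\zeta$. Using compact inductions from $KZ$, we similarly obtain the functor of Theorem 1.2.2.

The rest of the proof treats both cases together. In the fixed case, all Ext groups are taken in $\mathcal A_\zeta$ and $\operatorname{Coh}\mathcal X_\zeta$, and standard pairs are $(\pi_\sigma,k[T_p])$. Otherwise, standard pairs are $(\pi_\sigma[u^{\pm1}],k[T_p,u^{\pm1}])$.

**Proposition 6.1.1.** *If $\pi\in\mathcal A^{\rm fg}$ and $\tau$ has finite length, then*
$$R\operatorname{Hom}_G(\pi,\tau)\xrightarrow{\sim}R\operatorname{Hom}_{\mathcal X}(F\pi,F\tau).$$

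*Proof.* We may assume that $\tau$ lies in one block. Then $F\tau$ is supported on $Z_\theta$.

Consider coherent sheaves on $\mathcal X$, on $\mathfrak X$, and on their common formal completion. By Proposition 2.4.2, the sheaves killed by a power of the ideal of $Z_\theta$ form the same Serre subcategory in all three categories. It has the Artin–Rees property in each.

So derived Hom into a bounded complex with cohomology in this subcategory can be computed with the same injective resolution in all three. In particular it is unchanged by completion. Theorem 5.3.1 now identifies the map in question with that of Proposition 4.3.2. ∎

### 6.2. Finite generation of Ext groups

Let $(\pi',\mathbb T)$ be a standard pair.

**Proposition 6.2.1.** *For $\pi\in\mathcal A^{\rm fg}$ and every $j$, the modules*
$$\operatorname{Ext}^j_G(\pi,\pi')[1/T_p],\qquad\operatorname{Ext}^j_{\mathcal X}(F\pi,F\pi')[1/T_p]$$
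*are finitely generated over $\mathbb T[1/T_p]$. The modules*
$$\operatorname{Ext}^j_G(\pi,\pi'/T_p),\qquad\operatorname{Ext}^j_{\mathcal X}(F\pi,F(\pi'/T_p))$$
*are finitely generated over $\mathbb T/T_p$.*

*Proof.* On the representation side, resolve $\pi$ by compact inductions of finite modules. This reduces us to Ext groups over $K$, or over $KZ$ in the fixed case.

If $\dim\sigma>1$, then over $K$ the representation $\pi'[1/T_p]$ is an admissible representation tensored with $\mathbb T[1/T_p]$, by (R2). If $\dim\sigma=1$, it differs from such a representation by an unramified family of twists of a finite length one. Likewise $\pi'/T_p$ is an admissible representation tensored with $\mathbb T/T_p$. Ext groups from a finite module to an admissible representation are finite. This proves the assertions about $G$.

On the Galois side, $F\pi'$ and $F(\pi'/T_p)$ are sheaves with $\mathbb T$-action. The local Ext sheaves into them from $F\pi$ are coherent, since $\mathcal X$ has noetherian formal charts. View these as sheaves on $\mathcal X_c\times S_i$, for $i=1,0$ respectively and $c$ large. By the local-to-global spectral sequence, it suffices to show that their cohomology groups are finitely generated over $S_i$.

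Let $\mathcal Z_i\subset\mathcal X_c\times S_i$ be the closed substack where $\delta_D$ is the inverse central character of $\pi'$. On it define the coherent sheaf
$$\mathcal H_i=H^2_{\rm Herr}(D\otimes\mathcal R_i^*(1)).$$
Over a finite ring it corepresents $\operatorname{Hom}_{\mathcal G}(\rho,\mathcal R_i\otimes-)$, by Tate duality.

Our Ext sheaves are supported on $\operatorname{supp}\mathcal H_i$. Indeed, if $(x,\mathfrak n)$ is in their support, then $F^0(\pi'/\mathfrak n)$ is nonzero at $x$. This forces the determinant condition. It also forces $M(\pi'/\mathfrak n)e\otimes_E\rho_x\ne0$, so that $\rho_x$ maps nontrivially to $\mathcal R_{i,\mathfrak n}$.

Take $c$ large enough that $\mathcal Y_i$ maps to $\mathcal X_c$. The map $D\to\mathcal R_i\otimes\mathcal L_2$ on $\mathcal Y_i$ induces a surjection $\mathcal H_i\to\mathcal L_2$, and hence a morphism
$$\mathcal Y_i\to\mathbb P(\mathcal H_i).$$
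Over finite rings both sides classify surjections from $\rho$ onto a line bundle twist of $\mathcal R_i$, with the prescribed determinant. By Lemma 2.4.1, this morphism is an isomorphism.

Coherent sheaves on $\mathcal Y_i$ have finitely generated cohomology over $S_i$. This is clear for $i=0$. For $i=1$, use (4) and compute with the cochain complex of $C^0$, followed by torus invariants. Each term is a weight space of a finite module over a finitely generated algebra whose generators all have weight $-1$. It is therefore finite over $S_1$.

Finally, we descend this finiteness to coherent sheaves $\mathcal F$ supported on $\operatorname{supp}\mathcal H_i$, by noetherian induction. After filtering, assume that $\mathcal F$ is a module on its reduced support $\mathcal W$. The proper map $f:\mathbb P(\mathcal H_i|_{\mathcal W})\to\mathcal W$ is a nonempty projective bundle over a dense open substack. So the cone of $\mathcal F\to Rf_*f^*\mathcal F$ is a bounded coherent complex with smaller support. The induction hypothesis finishes the proof. ∎

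### 6.3. Full faithfulness

**Theorem 6.3.1.** *The functors of §6.1 are fully faithful.*

*Proof.* Fix $\pi\in\mathcal A^{\rm fg}$ and a standard pair $(\pi',\mathbb T)$. Let $\mathcal C$ be the cone of
$$R\operatorname{Hom}_G(\pi,\pi')\to R\operatorname{Hom}_{\mathcal X}(F\pi,F\pi').$$
It is a complex of $\mathbb T$-modules.

Every maximal ideal $\mathfrak n$ of $\mathbb T$ is generated by a regular sequence. The representation $\pi'\otimes_{\mathbb T}^L\mathbb T/\mathfrak n=\pi'/\mathfrak n$ has finite length. So Proposition 6.1.1 gives
$$\mathcal C\otimes^L_{\mathbb T}\mathbb T/\mathfrak n=0.$$

By Proposition 6.2.1, the complexes $\mathcal C[1/T_p]$ and $\mathcal C\otimes^L_{\mathbb T}\mathbb T/T_p$ have finitely generated cohomology in each degree, over $\mathbb T[1/T_p]$ and $\mathbb T/T_p$ respectively. Apply Nakayama's lemma successively along the regular sequences. Both complexes vanish. The second vanishing says that $T_p$ acts invertibly on $\mathcal C$, and the first then gives $\mathcal C=0$.

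It remains to see that the standard representations generate the bounded derived category under shifts, cones and summands.

With a fixed central character, every finitely generated representation is filtered by quotients of various $\pi_\sigma$. By (R1), each is either $\pi_\sigma$ itself or of finite length. Proposition 6.1.1 has already handled the latter.

Without a central character, let $\pi''\in\mathcal A^{\rm fg}$. By (1), it is quasi-isomorphic to $C_\bullet\otimes\pi''$. This complex is the filtered union of subcomplexes whose terms are finite sums of compact inductions of finite modules from open subgroups of $K$.

Since $\mathcal A$ is locally noetherian, Ext out of $\pi''$ commutes with this uniformly bounded filtered union. The identity of $\pi''$ therefore factors through one of the subcomplexes. Its terms are filtered by representations $\operatorname{c-Ind}_K^G\sigma$, and these are summands of the standard representations $\pi_\sigma[u^{\pm1}]$. ∎
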